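# Every manifold is a leaf, but not in bounded codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each n we construct a single C^∞ foliation of a closed manifold, of codimension 4n+4, that has every connected smooth n-manifold as a leaf. We also show that for each q, in all large dimensions, there is an open manifold that is not homeomorphic to a leaf of any C⁰ foliation of codimension at most q of a closed manifold. Thus the leaf realization problem has a positive answer when the codimension is unrestricted, and a negative answer in each fixed codimension, including codimension two.

## 1. Introduction

Sondow [So] asked which open manifolds are leaves of foliations of compact manifolds.

**Codimension one.** Every open surface is a leaf, by Cantwell and Conlon [CC]. Ghys [G1] and Inaba, Nishimori, Takamura and Tsuchiya [INTT] found 3-manifolds that are not. Further non-leaves are due to Attie and Hurder [AH], and to Meniño Cotón and Schweitzer [MS], whose C² non-leaves include exotic ℝ⁴'s.

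**Higher codimension.** Schweitzer [Sc] states the problem as follows:

> "It is still an open problem whether every smooth open manifold of dimension greater than 2 is diffeomorphic to a leaf of a codimension two (or higher) foliation."

The best previous results that I know are these.

- Ghys [G2] realized, in one codimension-two foliation, all bi-infinite chains of two particular blocks.
- Meniño Cotón [MC] found 5-manifolds that are C^∞ leaves in codimension two but not C² leaves in codimension one. He notes that it was unknown whether *any* C⁰ codimension-one non-leaf is a leaf in higher codimension.
- Álvarez López and Barral Lijó [AB] proved that every connected Riemannian manifold of bounded geometry is a leaf of a compact lamination. Their ambient spaces are not manifolds.
- Attie and Hurder [AH] and Zeghib [Z] found *quasi-isometry types* that are not realized by leaves in any codimension. These results obstruct a metric, not the underlying manifold.

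We prove two theorems. Manifolds are Hausdorff and second countable. A closed manifold is compact and without boundary, and need not be connected. A leaf is *proper* if it is an embedded submanifold.

**Theorem A.** *For every n ≥ 2 there is a closed smooth manifold with a C^∞ foliation of dimension n and codimension 4n+4 such that every connected smooth n-manifold without boundary is diffeomorphic to a proper leaf.*

In particular, all known codimension-one non-leaves are leaves in higher codimension. All exotic ℝ⁴'s are leaves of one foliation of a closed 24-manifold.

**Theorem B.** *For every q there is n(q) such that the following holds for all n ≥ n(q). There is a simply connected open smooth n-manifold that is not homeomorphic to a leaf of any C⁰ foliation of codimension at most q of a closed topological manifold.*

So the least codimension that suffices for all n-manifolds is at most 4n+4 and tends to infinity with n. We do not determine its growth rate. Nor do we decide whether codimension two suffices in small dimensions such as 3 and 4.

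**Method.** Theorem A develops an idea of Funar and Grimaldi [FG]. They cut a manifold of bounded geometry and linear growth along hypersurfaces that have finitely many models and uniform product collars. In their §4 they insert long cylinders at such cuts, which spreads out the topology without changing the manifold.

A general manifold admits no exhaustion with finitely many boundary models. However, we recover both finiteness and product collars by cutting in 2n+1 directions at once (§2). We then stretch all the collars at once (§3). While a leaf crosses a long collar, its transverse coordinates drift to values that name the next piece. If the collars lengthen fast enough, this drift extends smoothly to a compactification. As in [G2], Thurston's h-principle then closes up the foliation (§4).

Theorem B (§§5–7) is proved independently, by an embedding obstruction built from Steenrod squares. For a related non-embedding theorem in codimension one, see Ding, Wang and Yao [DWY].

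## 2. Finitely many tiles

In §§2–4 put N = 2n+1 and

$$Q=(-2,2)^N,\qquad \Gamma=\{y\in\mathbb R^N: 0\le y_i\le 2y_j\text{ for all }i,j\}.$$

Fix a smooth function φ₀ ≥ 0 on ℝ that is positive exactly on (−1,1) and satisfies $\sum_{m\in\mathbb Z}\varphi_0(t-m)=1$. Put $\varphi(y)=\prod_i\varphi_0(y_i)$.

We use Federer's criterion [F, Theorem 4.18]. A properly embedded submanifold M ⊂ ℝ^N has reach at least R if and only if

$$\operatorname{dist}(y'-y,T_yM)\le |y'-y|^2/(2R)\qquad(y,y'\in M).\tag{1}$$

In that case the open normal R-tube is embedded, and the second fundamental form has norm at most 1/R. Inequality (1) is automatic when |y′−y| ≥ 2R. Every compact submanifold, possibly with boundary, satisfies (1) after a sufficiently large dilation.

**Lemma 1.** *For every R > 0, every connected n-manifold M has a proper embedding in ℝ^N with reach at least R and with its R-neighbourhood contained in Γ.*

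*Proof.* If M is compact, embed it, dilate and translate. Suppose M is not compact. Write ℝ^N = ℝ^{2n} × ℝ orthogonally, with the last axis along (1,…,1). Then Γ contains a round cone about the positive last axis.

Take an embedding f: M → ℝ^{2n}, a proper smooth function h: M → [0,∞), and regular values min h < t₁ < t₂ < ⋯ tending to infinity. Choose disjoint product collars of the levels h⁻¹(t_j), with h as the collar coordinate.

Define κ: M → M to be the identity outside the collars, and (v,t) ↦ (v,β_j(t)) in the j-th collar. Here β_j(t) = t near the ends of the collar, and β_j(t) = t_j near t_j. Then (fκ,h) is a proper embedding. Near height t_j its image is a cylinder over the compact manifold V_j = f(h⁻¹(t_j)).

Choose constants C_j and D_j such that

$$\operatorname{dist}(w-v,T_vV_j)\le C_j|w-v|^2,\qquad |v|\le D_j\qquad(v,w\in V_j).$$

Cut at the heights t_j to obtain compact pieces M₀, M₁, …. Dilate each M_j by a factor λ_j ≥ 1. Take the factors so large that each piece satisfies (1), its cylindrical ends have length greater than 2R, and $\lambda_{j-1},\lambda_j\ge16RC_j$.

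After vertical translation, join consecutive pieces by necks

$$\{(\lambda(t)v,t):v\in V_j\}.$$

Here λ passes monotonically from $\lambda_{j-1}$ to $\lambda_j$, is constant for a length greater than 2R at both ends, and satisfies |λ′|, |λ″| ≤ η. By lengthening the neck we can make η as small as we like.

Let y = (λ(t)v,t) and y′ = (λ(s)w,s) lie on a neck, extended by the two adjacent cylindrical ends. Put ρ = |y′−y|. If ηD_j ≤ 1, then λ(t)|w−v| ≤ 2ρ. Subtracting the tangent vector (s−t)(λ′(t)v,1) from y′−y leaves the horizontal vector

$$\lambda(t)(w-v)+(\lambda(s)-\lambda(t))(w-v)+\bigl(\lambda(s)-\lambda(t)-\lambda'(t)(s-t)\bigr)v.$$

The distance from y′−y to the tangent space at y is therefore at most

$$\bigl(4C_j/\lambda(t)+2\eta+\eta D_j/2\bigr)\rho^2.$$

For small η this is at most ρ²/(2R). Any two points at distance less than 2R lie in one piece or in one extended neck, so (1) holds everywhere.

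The widths of all pieces and necks are fixed before their heights are chosen. Place M₀ high enough, and then make the initial constant part of each neck long enough. This puts the R-neighbourhood inside Γ. Inserting the necks does not change the diffeomorphism type. ∎

For M ⊂ ℝ^N and k ∈ ℤ^N, define the *tile* M[k] = (M−k) ∩ Q. For y ∈ ℝ^N put

$$I(y)=\{i:y_i\in\mathbb Z+[\tfrac13,\tfrac23]\}.$$

Call a submanifold *adapted* if, at each of its points y, it is tangent to the coordinate vectors e_i for all i ∈ I(y). This is our product collar condition.

**Proposition 2.** *There is a finite set 𝒯 of adapted, properly embedded n-submanifolds of Q, including ∅, with the following property. Every connected n-manifold is diffeomorphic to a properly embedded M ⊂ ℝ^N such that M[k] ∈ 𝒯 for all k, and M[k] = ∅ for k ∉ Γ.*

*Proof.* **Step 1: rounding.** This step is a variant of the reconstruction of a submanifold from approximate tangent planes; compare [FMN].

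Embed M by Lemma 1, with R large in terms of n. All implied constants below depend only on n and φ. On the 5√N-neighbourhood of M, let π be the nearest-point projection and put v(y) = y−π(y). Let P(y) be the orthogonal projection onto the normal space at π(y). The bound on the second fundamental form gives

$$DP=O(1/R),\qquad Dv=P+O(1/R).$$

Fix, independently of M, a finite 1/R-net in the compact set

$$\{\text{orthogonal projections of rank }N-n\}\times\{v:|v|\le2\sqrt N\}.$$

Label each lattice point k within distance 2√N of M by a point (P_k,v_k) of the net within 1/R of (P(k),v(k)). Leave the other lattice points unlabelled.

Let 𝒪 be the set of y such that every lattice point k with $|y-k|_\infty\le1$ is labelled. This set is open. It contains the √N-neighbourhood of M and lies within distance 3√N of M. On 𝒪 put

$$\tilde P(y)=\sum_k\varphi(y-k)P_k,\qquad \tilde v(y)=\sum_k\varphi(y-k)\bigl(v_k+P_k(y-k)\bigr).$$

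These differ from P and v by O(1/R) in the C¹ norm. Let Π be the spectral projection of $\tilde P$ for the eigenvalues greater than 1/2. It is smooth, and Π−P = O(1/R) in C¹. Define

$$M'=\{y\in\mathcal O:\Pi(y)\tilde v(y)=0\}.$$

Since P is injective on the image of Π, the defining equation is equivalent to v+E = 0, where $E=P\Pi\tilde v-v$. The vector E(y) is normal to M at π(y), and E = O(1/R) in C¹.

Every solution thus has |v| < 1. By the contraction principle, each unit normal disc contains exactly one solution, and it depends smoothly on the centre. So M′ is the graph of a small normal section, and is a properly embedded copy of M.

The set (M′−k) ∩ (−5,5)^N is determined by the labels within a bounded distance of k. It therefore belongs to a finite family that is independent of k and M.

**Step 2: creating collars.** By Sard's theorem, there is one vector in [0,1]^N that translates every member of this finite family into a position transverse to all the flats

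$$\{y:y_i=m_i+\tfrac12\text{ for }i\in J\},\qquad J\subset\{1,\dots,N\},\quad m_i\in\mathbb Z.$$

Translate M′ by this vector.

Choose a smooth σ: ℝ → ℝ with σ(t+1) = σ(t)+1, with σ = 1/2 on [1/4,3/4], and with σ′ > 0 on (−1/4,1/4). Put

$$s_\lambda(y)=(1-\lambda)y+\lambda(\sigma(y_1),\dots,\sigma(y_N)),\qquad0\le\lambda\le1.$$

For λ < 1 this map is a diffeomorphism. The image of ds₁ at y is the tangent space of one of the above flats through s₁(y). Hence every $s_\lambda$ is transverse to M′.

It follows that λ is a submersion on the properly embedded manifold $\{(y,\lambda):s_\lambda(y)\in M'\}$. Near the sets (k+[0,1]^N) × [0,1], this manifold has only finitely many forms up to translation. So the vector field ∇λ/|∇λ|² on it is bounded. Its flow gives a diffeomorphism from M′ to M″ = s₁⁻¹(M′).

Since $|s_1(y)-y|_\infty\le1$, the tiles of M″ belong to a fixed finite family. They are adapted because ds₁(e_i) = 0 for i ∈ I(y). Finally, M″ lies within a distance of M bounded in terms of n. For large R this gives M″[k] = ∅ when k ∉ Γ. ∎

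## 3. A foliation that reads the tiles

Let 𝔛 be the set of all M ⊂ ℝ^N whose tiles all belong to 𝒯. Each such M is an adapted, properly embedded n-submanifold, possibly empty or disconnected.

As a closed subset of $\mathcal T^{\mathbb Z^N}$, the space 𝔛 is compact, metrizable and totally disconnected. The set {(y,M) : y ∈ M} is closed in ℝ^N × 𝔛. Let $\mathfrak X_\Gamma\subset\mathfrak X$ be the closed subset on which M[k] = ∅ for all k ∉ Γ.

Fix smooth functions a and θ on ℝ such that:

- a ≥ 0 is 1-periodic, with zero set exactly ℤ+[1/3,2/3];
- θ is nondecreasing, θ(t+1) = θ(t)+1, and θ = 0 on [−2/5,2/5].

Then aθ′ = 0. Apply θ to vectors coordinatewise, and put φ_k(y) = φ(θ(y)−k). If φ_k(y) > 0, then $|y-k|_\infty<3/5$. For fixed y, the lattice points k with φ_k(y) > 0 are distinct modulo 2.

### 3.1. Naming the tiles

Let 𝒵 be the finite-dimensional vector space of maps ζ: (ℤ/2)^N × 𝒯 → ℝ^{n+1} with ζ(·,∅) = 0. For ζ ∈ 𝒵 define

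$$z(y,M)=\sum_k\varphi_k(y)\,\zeta(k\bmod2,M[k]).$$

This function is continuous on ℝ^N × 𝔛, and is invariant under simultaneous translation of y and M by 2ℤ^N.

**Lemma 3.** *For almost every ζ there is δ ∈ (0,1) with the following property. If y ∈ M ∈ 𝔛 and y′ ∈ M′ ∈ 𝔛 satisfy*

$$|y-y'|<\delta,\qquad |z(y,M)-z(y',M')|<3\delta,$$

*then M and M′ coincide in the unit ball about y.*

*Proof.* We first show that, for almost every ζ,

$$y\in M,\quad z(y,M)=z(y,M'),\quad\varphi_k(y)>0\quad\Longrightarrow\quad M[k]=M'[k].\tag{2}$$

Fix k and the tiles M[j] and M′[j] for $|j-k|_\infty\le1$, with M[k] ≠ M′[k]. There are countably many such choices. Each determines the n-manifold Y = {y ∈ M : φ_k(y) > 0}, and the function z(y,M)−z(y,M′) on Y × 𝒵.

For y ∈ Y this function is linear in ζ. The free variable ζ(k mod 2, M[k]) occurs in it with coefficient φ_k(y) > 0. Its zero set in Y × 𝒵 is therefore a submanifold of dimension dim 𝒵 − 1, whose projection to 𝒵 has measure zero. This proves (2).

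Suppose that (2) holds but no δ works. Take counterexamples with δ → 0. After translating by 2ℤ^N and passing to a subsequence, they converge to pairs (y,M) and (y,M′) with y ∈ M and z(y,M) = z(y,M′).

Choose k with φ_k(y) > 0. By (2), M[k] = M′[k]. Since 𝒯 is finite, the same equality holds far along the sequence. The unit balls in question eventually lie in k+Q, a contradiction. ∎

Fix such ζ and δ. In (ℝ/2ℤ)^N × ℝ^{n+1} define

$$\Lambda=\{(y\bmod2,\ z(y,M)):y\in M\in\mathfrak X\},$$

$$\Sigma_0=\{(y\bmod2,\ z):y\in M\in\mathfrak X,\ |z-z(y,M)|<\delta\}.$$

The set Λ is compact and lies in Σ₀. We claim:

**(∗)** *If y ∈ M ∈ 𝔛 and |z−z(y,M)| < δ, then Σ₀ coincides with M × ℝ^{n+1} near (y,z).*

Nearby points of M × ℝ^{n+1} lie in Σ₀ by continuity. Conversely, let (y′,z′) ∈ Σ₀ be within δ of (y,z). After a translation by 2ℤ^N, there is M′ ∈ 𝔛 with y′ ∈ M′ and |z′−z(y′,M′)| < δ. Lemma 3 gives y′ ∈ M. This proves (∗).

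In particular, Σ₀ is an embedded submanifold of dimension 2n+1.

### 3.2. Stretching the collars

Identify $\mathfrak X_\Gamma$ with a compact subset C ⊂ ℝ, and write M_p for the manifold corresponding to p ∈ C.

For each k, the function p ↦ ζ(k mod 2, M_p[k]) is locally constant on C. Extend it to a smooth function ζ_k on ℝ. We take all these extensions to be supported in one compact interval, with ζ_k = 0 for k ∉ Γ. Put

$$\Omega(c,p)=\sum_k\varphi(c-k)\zeta_k(p),\qquad(c,p)\in\mathbb R^N\times\mathbb R.$$

Then Ω(θ(y),p) = z(y,M_p) for p ∈ C.

On the support of Ω we have |c_j| ≤ 2|c_i|+3 for all i and j. So each function φ₀(c_i−m) ∂Ω/∂c_i has compact support. Choose positive numbers ε_m, for m ∈ ℤ, so small that the series

$$\varepsilon(t)=\sum_m\varepsilon_m\varphi_0(t-m),\qquad G_i(c,p)=\sum_m\varepsilon_m\varphi_0(c_i-m)\frac{\partial\Omega}{\partial c_i}$$

converge in the Schwartz spaces of ℝ and ℝ^{N+1}. Thus ε > 0 and G_i = ε(c_i) ∂Ω/∂c_i.

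Being Schwartz functions, ε and G_i extend smoothly by zero when each c_j is allowed to range over ℝP¹ = ℝ ∪ {∞}. The vector field ∂/∂c_j also extends smoothly to ℝP¹.

Consider the manifold

$$Z=(\mathbb R/2\mathbb Z)^N\times\mathbb R^{n+1}\times(\mathbb RP^1)^N\times\mathbb R\times(\mathbb R/\mathbb Z)^n,$$

with coordinates (u,z,c,p,x). Choose b₁,…,b_N ∈ ℝ^n, any n of which are linearly independent. Define smooth vector fields on Z by

$$X_i=\bigl(a(u_i)+\varepsilon(c_i)\bigr)\partial_{u_i}+\theta'(u_i)\bigl(\varepsilon(c_i)\partial_{c_i}+G_i\cdot\partial_z\bigr)+b_i\cdot\partial_x .$$

These fields commute. To see this, work on the dense open set Z° where c is finite, and replace the coordinate z by z−Ω(c,p). The term involving G_i disappears, and the remaining coefficients of X_i depend only on (u_i,c_i).

Put

$$\Sigma=\Sigma_0\times(\mathbb RP^1)^N\times\mathbb R\times(\mathbb R/\mathbb Z)^n,$$

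$$K=\Lambda\times(\mathbb RP^1)^N\times C\times(\mathbb R/\mathbb Z)^n.$$

Then Σ is a submanifold of Z of dimension 5n+3 and codimension N−n. The subset K ⊂ Σ is compact.

**Proposition 4.** *The manifold Σ carries a smooth n-dimensional foliation 𝓕 such that every connected n-manifold is diffeomorphic to a proper leaf contained in K.*

*Proof.* Take a point of Σ. By (∗), its tangent space consists of the vectors whose u-component lies in T_yM, for some y ∈ M ∈ 𝔛 with y mod 2 = u.

For i ∈ I(y) we have e_i ∈ T_yM. In particular |I(y)| ≤ n. For i ∉ I(y), the u-component of X_i is a nonzero multiple of e_i. Hence the X_i together with TΣ span TZ at this point.

The X_i are also linearly independent there. Suppose that $\sum\mu_iX_i=0$. The u-components give μ_i = 0 for i ∉ I(y). The x-component then gives $\sum_{i\in I(y)}\mu_ib_i=0$, so all μ_i vanish.

On the open set where they are independent, the X_i therefore define an N-dimensional foliation 𝒢 transverse to Σ. Let 𝓕 be the induced foliation of Σ. It has dimension n.

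Since a+ε∘θ is positive and bounded,

$$T(t)=\int_0^t\frac{ds}{a(s)+\varepsilon(\theta(s))}$$

is a diffeomorphism of ℝ. This is the map that stretches the collars. For p ∈ C define Φ_p: ℝ^N → Z° by

$$\Phi_p(y)=\Bigl(y\bmod2,\ \ \Omega(\theta(y),p),\ \ \theta(y),\ \ p,\ \ \sum_iT(y_i)b_i\bmod1\Bigr).$$

Using aθ′ = 0, we obtain ∂Φ_p/∂y_i = T′(y_i)X_i. So, in the coordinates T(y_i), the map Φ_p is a complete orbit of the commuting flows. Its image is an entire leaf of 𝒢.

The map Φ_p is injective, because y mod 2 and θ(y) determine y. It is proper as a map to Z°, because θ(y)−y is bounded. Hence it is an embedding.

We have Φ_p(M_p) ⊂ K. By (∗), the set Φ_p⁻¹(Σ) coincides with M_p near each point of M_p. Thus M_p is open and closed in Φ_p⁻¹(Σ).

If M_p is nonempty and connected, it follows that Φ_p(M_p) is a component of the intersection of Σ with a leaf of 𝒢. It is therefore a proper leaf of 𝓕. By Proposition 2, every connected n-manifold occurs as some M_p. ∎

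## 4. Proof of Theorem A

We use the relative form of Thurston's h-principle [T], as stated in [Me, Theorem 1.2].

**Theorem (Thurston).** *Let V be a compact manifold with a smooth Haefliger structure γ of codimension at least 2 and normal bundle ν. Let ω: TV → ν be a bundle epimorphism that equals the differential of γ near ∂V. Then V has a smooth foliation of that codimension which agrees with γ near ∂V.*

Recall that any smooth map f to a foliated manifold pulls the foliation back to a Haefliger structure. The differential of this structure is df followed by projection to the normal bundle.

Choose a proper smooth function g: Σ → [0,∞) that vanishes on an open neighbourhood O of K and has 1 as a regular value. Then

$$D=\{(\xi,t)\in\Sigma\times\mathbb R:g(\xi)+t^2=1\}$$

is a closed manifold containing O × {1} as an open subset. Put W = D × S¹, and let f: W → Σ × S¹ be the projection.

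Foliate Σ × S¹ by the sets (leaf of 𝓕) × (point). This foliation has codimension 4n+4. Let γ be its pullback by f.

Choose a vector field 𝐧 along D that is transverse to D and equals ∂_t on O × {1}. The map (v,s) ↦ v+s𝐧 gives a bundle isomorphism

$$TW=TD\oplus\mathbb R\ \longrightarrow\ f^*(T\Sigma\oplus\mathbb R)=f^*T(\Sigma\times S^1).$$

It equals df over O × {1} × S¹. Let ω be this isomorphism followed by projection to the normal bundle.

Choose a compact codimension-zero submanifold B ⊂ O with K in its interior. Apply Thurston's theorem to W minus the interior of B × {1} × S¹. This gives a foliation of W that agrees with 𝓕 × (points) near K × {1} × S¹.

A leaf of 𝓕 contained in K has compact saturated closure inside the region where the foliation is unchanged. So it remains an entire proper leaf in W. Proposition 4 now gives Theorem A. ∎

## 5. A vanishing theorem for Steenrod squares

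We now discard the notation of §§2–4. Cohomology has coefficients in 𝔽₂ unless others are shown.

Let W be a closed topological manifold. Its total cohomology is a finite set. Let A = C*(W;𝔽₂) be its E_∞ algebra of cochains. For a commutative 𝔽₂-algebra S put A_S = A ⊗ S.

We work in the stable symmetric monoidal ∞-category of A_S-modules [Lu]. All tensor products and Homs are derived. A class in H^m(E) is a homotopy class of module maps A_S → E[m].

We recall the standard construction of the total Steenrod square. For a module E let

$$\mathcal P(E)=(E\otimes_{A_S}E)^{hC_2}$$

be the homotopy fixed points of the interchange of factors. Its cohomology is a module over

$$H^*\mathcal P(A_S)=H^*(W;S)[\tau],$$

where τ generates H¹(BC₂). In characteristic two, 𝒫(E[m]) ≃ 𝒫(E)[2m]. So the tensor square of a class z ∈ H^m(E) gives a class P(z) ∈ H^{2m}𝒫(E). It has the following properties.

**(P1)** Module maps induce H*(W;S)[τ]-linear maps on H*𝒫, and P is natural for them. Also P(z⊗z′) = P(z)P(z′) under the bilinear product induced by 𝒫(E) ⊗ 𝒫(E′) → 𝒫(E⊗E′).

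**(P2)** The forgetful map H*𝒫(E) → H*(E⊗E) sends P(z) to z⊗z. Its kernel is τH*𝒫(E), by the long exact sequence associated with 0 → 𝔽₂ → 𝔽₂[C₂] → 𝔽₂ → 0.

**(P3)** For E = A_S, elements $s_\alpha\in S$ and classes $z_\alpha\in H^m(W)$,

$$P\Bigl(\sum_\alpha s_\alpha z_\alpha\Bigr)=\sum_\alpha s_\alpha^2\sum_{j=0}^m Sq^{m-j}(z_\alpha)\,\tau^j.$$

For a single class with 𝔽₂ coefficients, (P3) is Steenrod's definition of the squares [SE]. The general case follows from multiplicativity and additivity. The cross terms in a sum are transfers, which vanish because C₂ acts trivially on $A_S\otimes_{A_S}A_S$.

Let g₁,…,g_d ∈ H*(W;S) be homogeneous. Let E_i be the cofibre of multiplication g_i: A_S[−deg g_i] → A_S, and let ι_i ∈ H⁰(E_i) be the image of 1. Form the Koszul module

$$\operatorname{Kos}(g)=E_1\otimes\cdots\otimes E_d,\qquad\iota=\iota_1\otimes\cdots\otimes\iota_d.$$

Say that y ∈ H^m(W;S) is *coherently killed* by (g_i) if some module map Kos(g) → A_S[m] sends ι to y.

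**Lemma 5.** *If y is coherently killed by g₁,…,g_d, then g₁⋯g_d P(y) is divisible by τ^d.*

*Proof.* Since g_iι_i = 0, we have g_i(ι_i⊗ι_i) = 0. By (P2), g_iP(ι_i) is divisible by τ. By (P1), g₁⋯g_d P(ι) is divisible by τ^d. Now apply the map that sends ι to y. ∎

This is analogous to the vanishing of products in negative Tate cohomology when the depth is at least two [BC]. See [La] for power operations in that setting.

**Proposition 6.** *Let U_i, V_i ∈ H\*(W) be homogeneous classes with deg U_i = deg V_i, for 1 ≤ i ≤ d. There is a nonzero polynomial F ∈ 𝔽₂[T₁,…,T_d] with the following property.*

*Let K be a field of characteristic two, and let p ∈ K^d satisfy F(p) ≠ 0. If y ∈ H^m(W;K) is coherently killed by (U_i−p_iV_i), then*

$$V_1\cdots V_d\,P(y)\equiv0\pmod{\tau^d}.$$

*Proof.* Let Λ = 𝔽₂[T₁,…,T_d] and

$$D=\operatorname{Hom}_{A_\Lambda}\bigl(\operatorname{Kos}(U_i-T_iV_i),A_\Lambda\bigr).$$

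The Koszul module is built from finitely many shifts of $A_\Lambda$. So H*(D) is finitely generated over Λ, and the formation of D commutes with derived base change Λ → S.

By generic freeness, there is F ≠ 0 such that every H^j(D)[1/F] is free over Λ[1/F]. A complex with free cohomology is quasi-isomorphic to its cohomology. Hence, whenever F is invertible in S, the natural map

$$H^*(D)\otimes_\Lambda S\longrightarrow H^*\operatorname{Hom}_{A_S}\bigl(\operatorname{Kos}(U_i-T_iV_i),A_S\bigr)\tag{3}$$

is an isomorphism.

Take S = K[ε₁,…,ε_d]/(ε₁²,…,ε_d²), with T_i ↦ p_i+ε_i. Since F(p) ≠ 0, the image of F is invertible. Compare (3) for S and for its quotient K. It follows that the module map witnessing that y is coherently killed lifts from K to S.

So y has a lift ỹ ∈ H^m(W;S) that is coherently killed by (U_i−(p_i+ε_i)V_i). Every element of the ideal (ε₁,…,ε_d) has square zero. Therefore (P3) gives P(ỹ) = P(y), which does not involve the ε_i. By Lemma 5,

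$$\prod_{i=1}^d\bigl(U_i-(p_i+\varepsilon_i)V_i\bigr)\,P(y)\equiv0\pmod{\tau^d}.$$

Take the coefficient of ε₁⋯ε_d. ∎

## 6. Test manifolds

Let SW(M) ⊂ H*(M) be the subalgebra generated by the Stiefel–Whitney classes of M. These classes are useful because they extend over any manifold in which M has a product neighbourhood.

**Proposition 7.** *For each d ≥ 1 there is n₀(d) with the following property. Let n ≥ n₀(d), let K be a finite field of characteristic two, and let p ∈ (K∖𝔽₂)^d. Then there are*

- *a closed, connected, simply connected smooth n-manifold M,*
- *homogeneous classes r, U_i, V_i ∈ SW(M) with deg U_i = deg V_i, and*
- *classes x_i ∈ H²(M;K),*

*for 1 ≤ i ≤ d, such that*

$$(U_i-p_iV_i)x_i=0,\qquad\bigl\langle rV_1\cdots V_d\,x_1^2\cdots x_d^2,[M]\bigr\rangle=1.\tag{4}$$

We use surgery below the middle dimension [W2, Theorem 1.2] in the following form. Let X be a simply connected complex of finite type with a stable vector bundle ξ. Let f: M → X be a map from a closed m-manifold, m ≥ 5, with TM stably isomorphic to f*ξ. Then f can be made ⌊m/2⌋-connected by a bordism over X that respects the bundle data.

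### 6.1. Six-manifolds

The first step prescribes a cubic form on a 6-manifold, in the spirit of Wall [W1].

**Lemma 8.** *For p ∈ K∖𝔽₂ there are a closed, connected, simply connected smooth 6-manifold N, classes u,v ∈ H²(N) that lift to integral classes, and a class x ∈ H²(N;K), such that*

$$(u-pv)x=0,\qquad\langle vx^2,[N]\rangle=1.$$

*Proof.* Let X be a finite product of copies of ℂP^∞, with an identification

$$H^2(X)=\mathbb F_2u\oplus\mathbb F_2v\oplus K.$$

Write [a] for the class corresponding to a ∈ K. Let Tr: K → 𝔽₂ be the trace, and put

$$\alpha=\frac{p+\sqrt p}{p^2+p}.$$

Define a linear functional μ on H⁶(X) = Sym³H²(X) by

$$\mu(u[a][b])=\operatorname{Tr}(pab),\qquad\mu(v[a][b])=\operatorname{Tr}(ab),$$

$$\mu(u^iv^{2-i}[a])=\operatorname{Tr}(p^i\alpha a)\qquad(i=0,1,2).$$

Let μ vanish on the products [a][b][c] and on cubic polynomials in u and v.

Every class in H₆(X;𝔽₂) is represented by a disjoint union of products of complex projective spaces. Represent μ in this way, and apply surgery over X × BSO. We obtain a simply connected N → X representing μ, such that H²(N) is spanned by H²(X) and w₂ = w₂(N). Write ∫ for K-linear evaluation on [N].

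Let (e_j) and (e_j*) be trace-dual bases of K over 𝔽₂, and put $x=\sum_je_j^*\otimes[e_j]$. The K-linear extension of the functional [a] ↦ Tr(βa) takes the value β on x. Hence

$$\int ux[b]=pb,\qquad\int vx[b]=b,\qquad\int u^iv^{2-i}x=p^i\alpha.$$

So (u−pv)x pairs to zero with u, with v, and with every [b].

For c = u or v, Wu's formula gives

$$\int w_2c[a]=\int Sq^2(c[a])=\int\bigl(c^2[a]+c[a]^2\bigr).$$

Using Tr(β²) = Tr(β), we obtain

$$\int w_2ux=p^2\alpha+\sqrt p,\qquad\int w_2vx=\alpha+1.$$

By the choice of α, the first value is p times the second. Thus (u−pv)x pairs to zero with all of H²(N;K), and it vanishes by Poincaré duality.

Finally, $\int vx^2=\sum_je_j^*e_j$. For every β ∈ K, the quantity $\operatorname{Tr}(\beta\sum_je_j^*e_j)$ is the trace of multiplication by β, which equals Tr β. Hence $\sum_je_j^*e_j=1$. ∎

### 6.2. An algebraic lemma

We next arrange for multiples of the classes u and v to become characteristic classes.

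For large b, there is a set Θ of at least 2^{b−1} nonzero vectors in 𝔽₂^b whose stabilizer in GL_b(𝔽₂) is trivial. Indeed, there are $2^{2^b-2}$ sets of that size. A nonidentity linear automorphism has at most (3/4)2^b orbits. So at most $2^{b^2+(3/4)2^b}$ sets have a nontrivial stabilizer.

Fix such b and Θ with 2^{b−1} ≥ b+2d. The set Θ is too large to lie in a hyperplane, so it contains a basis t₁,…,t_b. Regard its elements as linear forms in the t_j, and put Θ′ = Θ∖{t₁,…,t_b}. Let

$$\mathcal R=\mathbb F_2[t_1,\dots,t_b,u_1,v_1,\dots,u_d,v_d]/(u_i^4,v_i^4),$$

graded by giving each variable weight one.

Assign the 2d variables u_i, v_i to distinct elements of Θ′. For ℓ ∈ Θ, let $\lambda_\ell$ be the variable assigned to ℓ, or 0 if there is none. Put

$$\rho_\ell=\ell+\lambda_\ell,\qquad s_k=\sum_{\ell\in\Theta}\rho_\ell^k.$$

Let 𝒞 ⊂ ℛ be the subalgebra generated by the s_k with k ≥ k₀, where k₀ = 3d+8.

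**Lemma 9.** *There is a nonzero homogeneous Δ ∈ 𝒞 ∩ 𝔽₂[t] such that all Δt_j, Δu_i and Δv_i lie in 𝒞.*

*Proof.* We have $\rho_\ell^4=\ell^4$. Let 𝒞₀ ⊂ 𝔽₂[t] be the algebra generated by the elements $s_{4k}=\sum_\ell\ell^{4k}$ for k ≥ k₀. Let L be its fraction field.

The sequence $(s_{4k})$ satisfies the linear recurrence with characteristic polynomial $\chi(T)=\prod_\ell(T-\ell^4)$. The Hankel matrix

$$\bigl(s_{4(k_0+i+j)}\bigr)_{0\le i,j<|\Theta|}$$

is invertible, by its Vandermonde factorization, because the ℓ⁴ are distinct and nonzero. Solving for the coefficients of the recurrence shows that χ ∈ L[T].

So 𝔽₂(t₁⁴,…,t_b⁴) is the splitting field over L of the separable polynomial χ. A Galois automorphism is additive and permutes the ℓ⁴. It therefore induces an element of GL_b(𝔽₂) preserving Θ, which must be the identity. Hence every ℓ⁴ lies in L.

Now consider the equations

$$s_{4k+1}=\sum_\ell\ell^{4k}\rho_\ell,\qquad k_0\le k<k_0+|\Theta|.$$

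Their coefficient matrix is invertible over L. Clearing denominators gives a nonzero Δ ∈ 𝒞₀ with $\Delta\rho_\ell\in\mathcal C$ for all ℓ. Both algebras are graded, so we may replace Δ by a nonzero homogeneous component. Each variable of ℛ is a sum of some of the $\rho_\ell$, which proves the lemma. ∎

### 6.3. Proof of Proposition 7

Let $t^\beta$ and $t^\gamma$ be the lexicographically leading monomials of Δ and of $\prod_{\ell\in\Theta'}\ell$. For integers k,l ≥ 0 with 2k ≥ d+|γ|+2l, Lemma 9 shows that

$$r_0=\Delta^{2k-d}\,t^\gamma t_1^{2l}$$

belongs to 𝒞. The homogeneous polynomial

$$r_0\Delta^d\prod_{\ell\in\Theta'}\ell\tag{5}$$

has leading monomial t^e, where e = 2(kβ+γ+(l,0,…,0)). All entries of e are even. As k and l vary, |e| takes every sufficiently large even value.

Let Y = (SU(3)/SO(3))^h with 0 ≤ h ≤ 3. The Wu manifold SU(3)/SO(3) is simply connected, has dimension 5, and is nonzero in unoriented bordism. The unoriented bordism ring is a domain. So there is a Stiefel–Whitney monomial κ of degree 5h with ⟨κ(Y),[Y]⟩ = 1.

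Apply Lemma 8 to each p_i, obtaining (N_i,u_i,v_i,x_i). Put

$$X=N_1\times\cdots\times N_d\times Y\times\prod_{j=1}^b\mathbb CP^{e_j}.$$

Map ℛ to H*(X) by sending t_j to the j-th hyperplane class, and u_i, v_i to the classes of the same names.

Let η be a sum of complex line bundles over X whose first Chern classes reduce to the $\rho_\ell$, for ℓ ∈ Θ′. The zero set of a generic section of η has dimension

$$n=6d+5h+2|e|-2|\Theta'|.$$

By varying h and e we obtain every n beyond a bound that depends only on d.

This zero set has stable tangent bundle TX−η, and its homology class is dual to $\prod_{\ell\in\Theta'}\rho_\ell$. By surgery over X, replace it by a connected, simply connected M → X with the same two properties. Suppressing pullbacks, we have

$$\sum_iw_{2i}(M)T^i=\Bigl(\sum_iw_{2i}(N_1\times\cdots\times N_d\times Y)T^i\Bigr)\prod_j(1+t_jT)^{e_j+1}\prod_{\ell\in\Theta'}(1+\rho_\ell T)^{-1}.$$

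The m-th Newton polynomial in the coefficients of a power series is additive under products of series, and takes the value a^m on 1+aT. For m ≥ k₀ the first factor contributes zero, because 2m > 6d+15. Each e_j+1 is odd, so the remaining factors contribute s_m. Hence 𝒞 maps into SW(M).

Set

$$U_i=\Delta u_i,\qquad V_i=\Delta v_i,\qquad r=r_0\,\kappa(M).$$

These classes lie in SW(M), and (U_i−p_iV_i)x_i = 0 by Lemma 8. The number in (4) equals

$$\Bigl\langle\prod_i(v_ix_i^2)\cdot r_0\Delta^d\prod_{\ell\in\Theta'}\rho_\ell\cdot\kappa(TX-\eta),\ [X]\Bigr\rangle.$$

The first product is the top class of N₁ × ⋯ × N_d, so each $\rho_\ell$ may be replaced by ℓ. The middle factor then becomes (5), which is the top class of the product of projective spaces. So the last factor may be replaced by its restriction κ(Y) to Y. The number is therefore 1. ∎

## 7. Proof of Theorem B

For a closed connected manifold M, let M° be M with a point removed.

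**Theorem 10.** *Let 0 ≤ q < d and n ≥ n₀(d). For every closed topological (n+q)-manifold W, there is a closed, connected, simply connected smooth n-manifold M such that M° × ℝ^q is not homeomorphic to an open subset of W.*

*Proof.* There are only finitely many tuples (U_i,V_i) of homogeneous classes in H*(W) with deg U_i = deg V_i ≤ n. Let F be the product of the polynomials given by Proposition 6 for all these tuples.

For a large enough finite field K of characteristic two, there is p ∈ (K∖𝔽₂)^d with F(p) ≠ 0. Take M, r, U_i, V_i and x_i from Proposition 7 for this p.

Suppose that O = M° × ℝ^q is an open subset of W. Stiefel–Whitney classes are defined for topological manifolds and are natural under open embeddings. So the pullbacks of r, U_i and V_i to O are restrictions of classes on W. We denote these extensions by the same letters, and put g_i = U_i−p_iV_i.

Let ω generate $H^q_c(\mathbb R^q)$. Then

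$$H^*_c(O;K)=\tilde H^*(M;K)\cdot\omega.$$

Extension by zero is a map of A_K-modules

$$j:C^*_c(O;K)\longrightarrow A_K,$$

and it commutes with Steenrod squares on cohomology. Put

$$x=x_1\cdots x_d,\qquad y=j(x\omega)\in H^{2d+q}(W;K).$$

We claim that y is coherently killed by (g_i). Work first with modules over C*(O;K). Since g₁x₁ω = 0, the class x₁ω extends to a module map from the cofibre of g₁ to $C_c^*(O;K)[2+q]$. For i ≥ 2, the class x_i likewise extends to a map from the cofibre of g_i to C*(O;K)[2].

The tensor product of these maps sends the class ι of the Koszul module over O to xω. Precompose it with restriction from the Koszul module over W, and postcompose it with j. This proves the claim.

By Proposition 6, V₁⋯V_d P(y) is divisible by τ^d. Positive Steenrod squares vanish on ω, and x has degree 2d. So by (P3), the coefficient of τ^q in P(y) is j(x²ω). Since q < d, we conclude that

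$$0=rV_1\cdots V_d\;j(x^2\omega)=j\bigl(rV_1\cdots V_d\,x^2\,\omega\bigr).$$

By (4), the right-hand side evaluates to 1 on the mod 2 fundamental class of W. This is a contradiction. ∎

*Proof of Theorem B.* Put d = q+1 and let n ≥ max(n₀(d),3). There are countably many closed, connected, simply connected smooth n-manifolds up to diffeomorphism. Let L be the infinite connected sum of all of them, arranged along a ray. Then L is an open, simply connected smooth n-manifold.

Suppose that L is homeomorphic to a leaf of a C⁰ foliation of codimension q′ ≤ q of a closed manifold W. Let M be the manifold that Theorem 10 gives for W. The leaf contains a compact copy B of M minus an open ball, and the interior of B is homeomorphic to M°.

The leaf is simply connected, so it has trivial holonomy. By local Reeb stability, the interior of B has an open neighbourhood in W homeomorphic to M° × ℝ^{q′}.

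For C⁰ foliations this last step is justified as follows. Trivial holonomy lets the local transverse coordinates be glued into a topological submersion from a neighbourhood of B to ℝ^{q′}. A topological submersion with manifold fibres is a product near any compact subset of a fibre [Si, §6].

This contradicts Theorem 10. ∎

## References

[AB] J. A. Álvarez López, R. Barral Lijó, *Bounded geometry and leaves*, Math. Nachr. 290 (2017); and *Realization of manifolds as leaves using graph colorings*, arXiv:2002.08662.

[AH] O. Attie, S. Hurder, *Manifolds which cannot be leaves of foliations*, Topology 35 (1996).

[BC] D. Benson, J. Carlson, *Products in negative cohomology*, J. Pure Appl. Algebra 82 (1992).

[CC] J. Cantwell, L. Conlon, *Every surface is a leaf*, Topology 26 (1987).

[DWY] F. Ding, S. Wang, J. Yao, *On embedding all n-manifolds into a single (n+1)-manifold*, arXiv:math/0509579.

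[F] H. Federer, *Curvature measures*, Trans. Amer. Math. Soc. 93 (1959).

[FG] L. Funar, R. Grimaldi, *The ends of manifolds with bounded geometry, linear growth and finite filling area*, arXiv preprint, September 2002.

[FMN] C. Fefferman, S. Mitter, H. Narayanan, *Testing the manifold hypothesis*, J. Amer. Math. Soc. 29 (2016).

[G1] É. Ghys, *Une variété qui n'est pas une feuille*, Topology 24 (1985).

[G2] É. Ghys, *Topologie des feuilles génériques*, Ann. of Math. 141 (1995).

[INTT] T. Inaba, T. Nishimori, M. Takamura, N. Tsuchiya, *Open manifolds which are non-realizable as leaves*, Kodai Math. J. 8 (1985).

[La] M. Langer, *Dyer–Lashof operations on Tate cohomology of finite groups*, arXiv:1003.5595.

[Lu] J. Lurie, *Higher Algebra*, §§4.5 and 7.1.

[MC] C. Meniño Cotón, *Nonperiodic leaves of codimension one foliations*, arXiv:2404.10485.

[Me] G. Meigniez, *Quasi-complementary foliations and the Mather–Thurston theorem*, arXiv:1808.02377.

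[MS] C. Meniño Cotón, P. A. Schweitzer, *Exotic open 4-manifolds which are nonleaves*, Geom. Topol. 22 (2018); and *Exotic non-leaves with infinitely many ends*, arXiv:1808.08864.

[Sc] P. A. Schweitzer, *Riemannian manifolds not quasi-isometric to leaves in codimension one foliations*, arXiv:0911.4665.

[SE] N. E. Steenrod, D. B. A. Epstein, *Cohomology Operations*, Princeton, 1962.

[Si] L. C. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972).

[So] J. Sondow, *When is a manifold a leaf of some foliation?*, Bull. Amer. Math. Soc. 81 (1975), 622–624.

[T] W. Thurston, *The theory of foliations of codimension greater than one*, Comment. Math. Helv. 49 (1974).

[W1] C. T. C. Wall, *Classification problems in differential topology V: On certain 6-manifolds*, Invent. Math. 1 (1966).

[W2] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.

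[Z] A. Zeghib, *An example of a 2-dimensional no leaf*, in *Geometric Study of Foliations* (Tokyo, 1993), World Scientific, 1994.
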